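\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\abs}[1]{|#1|}
\newcommand{\Babs}[1]{\Big|#1\Big|}
\newcommand{\Norm}[2]{\|#1\|_{#2}}
\newcommand{\BNorm}[2]{\Big\|#1\Big\|_{#2}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\size}{\operatorname{size}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title[The norm of the Carleson operator]{The norm of the Carleson operator on vector-valued functions}
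\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{42A20, 42B20, 42C10, 46B09}

\begin{abstract}
Let $X$ be a Banach space with UMD constant $\beta$. For all $p\geq\max\{2,\beta^2\log^2(e\beta)\}$, we show that the norm of the Carleson operator on $L^p(\R;X)$ equals that of the Hilbert transform up to an absolute constant, and that the norm of the Walsh--Carleson operator likewise equals the UMD$_p$ constant. For every $1<p<\infty$, both norms are bounded by a fixed power of $\beta$. The main step is a Bessel-type inequality for tiles whose exponent is polynomial in $\beta$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the cost of the supremum in the theorems of Carleson and Hunt \cite{Carleson,Hunt} on Fourier series, and of Billard \cite{Billard} on Walsh--Fourier series, when the functions take values in a Banach space $X$. The individual partial sums are well understood. In the trigonometric case their norms are governed by the Hilbert transform on $L^p(\R;X)$, and in the Walsh case by the UMD (unconditional martingale differences) constant of $X$.

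Rubio de Francia \cite{RdF} proved that the maximal partial sum operator is bounded in UMD lattices, and asked about general UMD spaces. Hyt\"onen and Lacey \cite{HL:Walsh,HL:Fourier} covered the interpolation spaces between a UMD space and a Hilbert space, by way of a substitute for Bessel's inequality which they named tile-type. The question has now been answered in full, by Chang, Jiao, Os\k{e}kowski and Wu \cite{CJOW} for the Walsh system and by Di Plinio \cite{DP} for the trigonometric system. So the maximal operator is bounded exactly when the individual partial sums are uniformly bounded. This leaves the quantitative problem:
\begin{quote}
How much larger than a single partial sum operator can the maximal partial sum operator be?
\end{quote}
For classical singular integrals, comparisons of this kind have been studied closely. The norm of the Hilbert transform and the UMD constant are each dominated by the square of the other (see \cite{HNVW}), and Lorist and van Neerven \cite{LvN} have shown that both squares are needed.

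The proofs in \cite{CJOW,DP} do not give a polynomial comparison. Both start from martingale cotype $q_0$, say with constant $D$, and renorm the space so that Clarkson's inequality holds with an exponent of the order $q_0D^{q_0}$. This becomes the exponent of their Bessel-type inequality. Since $q_0$ can be as large as a multiple of the UMD constant, the resulting estimate for this exponent is exponential in general.

We prove that the loss is at most polynomial, and that there is no loss at all once $p$ exceeds $\beta^2\log^2(e\beta)$, where $\beta$ is the UMD constant on $L^2$. In that range, the maximal operator and a single partial sum operator have comparable norms, with constants that depend on neither $p$ nor $X$. For smaller $p$ we fall short of this: the loss is a factor $\beta^2\log^2(e\beta)$, and we do not know if any loss is necessary. The argument does not use the results of \cite{CJOW,DP}, or the scalar Carleson theorem.

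The new part is the Bessel-type inequality, which we call the size lemma. It is proved without renorming, in three steps. First, an explicit martingale with $L$ steps, on a group with roughly $2^{L^2}$ elements, shows that few Fourier coefficients of a bounded function can be large at one scale. Second, the large frequencies that appear above a typical point, at all scales together, lie near the span of a few of them. Third, the differences within such a span have few orders of magnitude, so that the first step is needed at only a few scales.

Several ingredients are borrowed. The first step is a polynomial form of Bourgain's Hausdorff--Young inequality \cite{Bourgain}, and it uses the submultiplicativity familiar from that theorem. Its martingale is modelled on the sparse random sets of Babai, Frankl and Simon \cite{BFS}. The second step is an adapted, vector-valued relative of Chang's lemma \cite{Chang}, with Riesz products used as by Pisier \cite{Pisier}. The third rests on a counting argument of Goemans, see \cite{Radzik}. The passage from a count of single tiles to the maximal operator, through levels of size and bounded projections on trees, follows the scheme of Di Plinio \cite{DP}; we arrange it so that the Hilbert transform is the only singular integral that appears. In the scalar case, a proof of Carleson's theorem by BMO methods and additive combinatorics has been given by Fragkos and Krause \cite{FK}.

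\section{Main results and preliminaries}

Let $X\neq\{0\}$ be a complex UMD space, with norm $\abs{\cdot}$. We write $\beta_p$ for the least constant such that
\begin{equation*}
  \BNorm{\sum_j\epsilon_jd_j}{L^p}\leq\beta_p\BNorm{\sum_jd_j}{L^p}
\end{equation*}
for all signs $\epsilon_j$ and all finite $X$-valued martingale difference sequences, the initial value being counted as a difference. We write $\hbar_p$ for the norm of the Hilbert transform $H$ on $L^p(\R;X)$, and
\begin{equation*}
  \beta:=\beta_2,\qquad\rho:=\beta^2\log^2(e\beta).
\end{equation*}
Throughout the paper, \emph{the constants implied by $\lesssim$ are absolute}.

Let $e_\xi(x):=e^{2\pi i\xi x}$, and let $w_n$, $n\in\N$, be the Walsh functions in the Paley order. The two maximal operators are
\begin{equation*}
  \mathscr{C}f(x):=\sup_{N\in\R}\abs{H(f\bar e_N)(x)},\qquad
  S^*f(x):=\sup_{N\in\N}\Babs{\sum_{n<N}\pair{f}{w_n}w_n(x)}.
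\end{equation*}
We denote by $\Norm{\mathscr{C}}{p}$ the norm of the first from $L^p(\R;X)$ to $L^p(\R)$, computed on $C_c^\infty(\R;X)$, and by $\Norm{S^*}{p}$ the norm of the second from $L^p(0,1;X)$ to $L^p(0,1)$.

\begin{theorem}\label{thm:main}
For every UMD space $X$ and every $p\in[2,\infty)$,
\begin{equation*}
  \hbar_p\leq\Norm{\mathscr{C}}{p}\lesssim\Big(1+\frac{\rho}{p}\Big)\hbar_p,\qquad
  \beta_p\lesssim\Norm{S^*}{p}\lesssim\Big(1+\frac{\rho}{p}\Big)\beta_p.
\end{equation*}
For $p\in(1,2]$, we have $\Norm{\mathscr{C}}{p}\lesssim(p')^3\rho\,\hbar_2$ and $\Norm{S^*}{p}\lesssim(p')^3\rho\,\beta$.
\end{theorem}

By the usual transference (see \cite[Section 3.3]{DP}), the upper bounds for $\mathscr{C}$ also hold for the maximal partial sums of Fourier series in $L^p(\T;X)$. Since $\hbar_2\lesssim\beta^2$ and $\beta\lesssim\hbar_2^2$, the theorem gives:

\begin{corollary}
The four quantities $\beta$, $\hbar_2$, $\Norm{S^*}{2}$ and $\Norm{\mathscr{C}}{2}$ are bounded by fixed powers of one another, up to absolute constants. In particular,
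\begin{equation*}
  \Norm{S^*}{2}\lesssim\beta^3\log^2(e\beta),\qquad\Norm{\mathscr{C}}{2}\lesssim\beta^4\log^2(e\beta).
\end{equation*}
\end{corollary}

We use the following standard facts \cite[Chapters 4 and 5]{HNVW}. The spaces $X$ and $X^*$ have the same constant $\beta$. The constant $\beta_p$ may be computed on dyadic martingales. For $p\geq2$, the scalar case shows that $\beta_p\gtrsim p$ and $\hbar_p\gtrsim p$. The letter $M$ stands for the uncentred Hardy--Littlewood maximal operator, and $\ave{g}_I$ for the average of $g$ on $I$.

The two systems will be treated together. In both we fix a finite range of consecutive dyadic lengths, and call a dyadic interval \emph{admissible} if its length is in this range. No estimate will depend on the range.

\emph{The trigonometric model.} The frequencies are the real numbers. We put $\kappa_p:=\hbar_p$ and $\tilde I:=3I$. With
\begin{equation*}
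  K_t(y):=\frac{y}{\pi\max\{\abs{y},t\}^2},\qquad\abs{K_t'(y)}\lesssim(t+\abs{y})^{-2},
\end{equation*}
we define, for $x\in I$,
\begin{equation*}
  T_I^\xi f(x):=e_\xi(x)\,\big((K_{\abs{I}/2}-K_{\abs{I}})*(f\bar e_\xi)\big)(x),\qquad
  \size(I,\xi):=\sup_{J\subseteq3I}\frac{1}{\abs{I}}\Babs{\int_Jf\bar e_\xi},
\end{equation*}
where $J$ runs over all intervals, dyadic or not. Note that $K_t-K_u$ is supported in $[-u,u]$ when $t<u$.

\emph{The Walsh model.} The frequencies are $\N$ with digitwise addition $\oplus$, so that $\abs{\xi-\eta}$ means the integer $\xi\oplus\eta$. This satisfies the triangle inequality. Here $e_\xi$ means $w_\xi$, all intervals lie in $[0,1)$, and the largest admissible length is $1$. We put $\kappa_p:=\beta_p$ and $\tilde I:=I$. If $\xi_I\in\{0,1\}$ is the binary digit of $\xi$ of weight $1/\abs{I}$, and $h_I$ is the Haar function, then
\begin{equation*}
  T_I^\xi f:=\xi_I\,w_\xi\pair{fw_\xi}{h_I}h_I,\qquad
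  \size(I,\xi):=\max_{J\text{ a half of }I}\abs{\ave{fw_\xi}_J}.
\end{equation*}
Recall that $w_\xi$ is constant on $I$ if $\xi<1/\abs{I}$, and has mean zero on $I$ otherwise.

In either model, let
\begin{equation*}
  \mathscr{M}f(x):=\sup_N\Babs{\sum_{I\ni x\text{ admissible}}T_I^Nf(x)},\qquad
  \hat f_I(\xi):=\ave{f\bar e_\xi}_I.
\end{equation*}
In the trigonometric model the sum telescopes, and for $f\in C_c^\infty$ it tends to $e_NH(f\bar e_N)$ as the range of lengths grows. In the Walsh model it is eventually equal to the $N$th partial sum, because $n<N$ exactly when the leading digit of $n\oplus N$ is a digit $1$ of $N$. By Fatou's lemma, it is enough to prove the upper bounds of Theorem~\ref{thm:main} for $\mathscr{M}$.

The Walsh identity also shows that every dyadic martingale transform with coefficients $0$ and $1$ is a partial sum operator conjugated by a Walsh function. Hence $\beta_p\lesssim\Norm{S^*}{p}$. The bound $\hbar_p\leq\Norm{\mathscr{C}}{p}$ is the choice $N=0$.

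\begin{lemma}\label{lem:basic}
Let $\abs{f}\leq1$ and $x\in I$. In both models:
\begin{enumerate}
\item[(a)] $\abs{T_I^\xi f(x)}\lesssim\size(I,\xi)\leq3Mf(x)\leq3$.
\item[(b)] If $\abs{I}\abs{\xi-\eta}<1$, then $\abs{T_I^\xi f(x)-T_I^\eta f(x)}\lesssim\abs{I}\abs{\xi-\eta}$.
\item[(c)] If $\delta\leq2$ is a power of two and $\size(I,\xi)>\delta$, then $\abs{\hat f_J(\xi)}\geq\delta/8$ for some dyadic $J\subseteq\tilde I$ of length $\delta\abs{I}/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the Walsh model, (a) and (c) are clear, and the difference in (b) vanishes. In the trigonometric model, put $k:=K_{\abs{I}/2}-K_{\abs{I}}$. Then (a) follows by integration by parts, since $\Norm{k'}{1}\lesssim1/\abs{I}$. Part (b) follows from $T_I^\xi f=(ke_\xi)*f$ and $\int\abs{yk(y)}\ud y\lesssim\abs{I}$.

For (c), take an interval in $3I$ on which the integral of $f\bar e_\xi$ has norm greater than $\delta\abs{I}$. After removing two end pieces of length at most $\delta\abs{I}/4$, we have a union of dyadic intervals of that length. The integral over this union has norm greater than $\delta\abs{I}/2$, so one of the averages has norm greater than $\delta/6$.
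\end{proof}

\section{The Hausdorff--Young exponent of a UMD space}

For a finite abelian group $G$ with normalized counting measure, let $\varphi(G)\leq1$ be the least constant such that
\begin{equation*}
  \Big(\frac{1}{\abs{G}}\sum_{\chi\in\hat G}\abs{\hat F(\chi)}^2\Big)^{1/2}\leq\varphi(G)\Norm{F}{L^2(G;X)}
\end{equation*}
for all $F:G\to X$.

\begin{proposition}\label{prop:HY}
There is an integer $r\geq2$, with $r\lesssim\beta^2\log(e\beta)$, such that
\begin{equation*}
  \varphi(G)\leq2\abs{G}^{-1/r}\qquad\text{for }G=\Z_2^n\text{ and }G=\Z_{2^n},\quad n\in\N.
\end{equation*}
\end{proposition}

This is immediate from the next two lemmas.

\begin{lemma}
If $K$ is a subgroup of $G$, then $\varphi(G)\leq\varphi(K)\varphi(G/K)$.
\end{lemma}

\begin{proof}
For $\psi\in\hat K$, let $F_\psi(x)$ be the Fourier coefficient at $\psi$ of the function $k\mapsto F(x+k)$ on $K$. Applying the definition of $\varphi(K)$ for each $x$ and averaging, we get
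\begin{equation*}
  \frac{1}{\abs{K}}\sum_{\psi\in\hat K}\Norm{F_\psi}{2}^2\leq\varphi(K)^2\Norm{F}{2}^2.
\end{equation*}
Now $F_\psi$ is a character of $G$ times a function on $G/K$, whose Fourier coefficients are the $\hat F(\chi)$ with $\chi|_K=\psi$. It remains to apply the definition of $\varphi(G/K)$ to each of these functions.
\end{proof}

\begin{lemma}
For some integer $2\leq r\lesssim\beta^2\log(e\beta)$, both $\varphi(\Z_2^r)$ and $\varphi(\Z_{2^r})$ are at most $\frac12$.
\end{lemma}

\begin{proof}
Let $L:=\lceil3\beta\rceil$ and $n:=4L^2$. Let $b$ be the least power of two with $b\geq32L^2$, and $r:=n\log_2b$. In either group $G$ there are elements $v_1,\ldots,v_n$ and characters $\chi_1,\ldots,\chi_n$ with
\begin{equation*}
  \chi_k(v_k)=-1,\qquad\abs{\chi_k(v_l)-1}\leq\frac{1}{8L^2}\quad(k\neq l).
\end{equation*}
In $\Z_2^r$ we use coordinates. In $\Z_{2^r}=\Z_{b^n}$ we take $v_l:=b^{n-l}$ and $\chi_k(x):=\exp(\pi ixb^{k-n})$, so that $\chi_k(v_l)=\exp(\pi ib^{k-l})$.

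Split $\{1,\ldots,n\}$ into $L$ blocks of $4L$ elements. Let $\omega=(\omega_1,\ldots,\omega_L)$ have independent coordinates, with $\omega_j$ uniform in the $j$th block, and let $\E_j$ be the conditional expectation given the first $j$ coordinates. Put
\begin{equation*}
  y(\omega):=\sum_{j=1}^Lv_{\omega_j},\qquad\chi_\omega:=\prod_{j=1}^L\chi_{\omega_j},\qquad
  \mu_\omega(\chi):=\sum_{j=1}^L(-1)^j(\E_j-\E_{j-1})[\chi\circ y](\omega).
\end{equation*}
For any $\omega$ and $\omega'$, the number $\chi_\omega(y(\omega'))$ is within $\frac18$ of $(-1)^{\#\{j:\omega_j=\omega_j'\}}$. We average over the $\omega'$ that agree with $\omega$ in the first $j$ coordinates. This shows that the value of $\E_j[\chi\circ y](\omega)$ at $\chi=\chi_\omega$ is within $\frac18$ of
\begin{equation*}
  (-1)^j\Big(1-\frac{1}{2L}\Big)^{L-j},
\end{equation*}
where the second factor is at least $\frac12$. Thus every term of $\mu_\omega(\chi_\omega)$ has real part at least $\frac34$, and
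\begin{equation*}
  \abs{\mu_\omega(\chi_\omega)}\geq\tfrac34L\geq2\beta\qquad\text{for every }\omega.
\end{equation*}

Given $F:G\to X$, consider
\begin{equation*}
  U_\omega(x):=\sum_{j=1}^L(-1)^j(\E_j-\E_{j-1})[F(x+y)](\omega)=\sum_{\chi\in\hat G}\mu_\omega(\chi)\hat F(\chi)\chi(x).
\end{equation*}
The norm of $U_\omega$ in $L^2(G;X)$ dominates its coefficient at $\chi_\omega$. On the other hand, for fixed $x$ it is a martingale transform of $\omega\mapsto F(x+y(\omega))$. Hence
\begin{equation*}
  4\beta^2\,\E\abs{\hat F(\chi_\omega)}^2\leq\E\Norm{U_\omega}{2}^2\leq\beta^2\Norm{F}{2}^2.
\end{equation*}
We apply this to $\bar\chi F$ in place of $F$, and average over $\chi\in\hat G$.
\end{proof}

From now on $r$ is as in Proposition~\ref{prop:HY}. We need two consequences of it.

\begin{lemma}\label{lem:oneScale}
Let $\abs{f}\leq1$ and $0<\delta\leq1$, and let $D>(10/\delta)^r$ be a power of two. Let $I$ be a dyadic interval, and $\Xi$ a set of frequencies at mutual distances at least $D/\abs{I}$, such that $\abs{\hat f_I(\xi)}\geq\delta$ for all $\xi\in\Xi$. Then $\#\Xi<D$.
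\end{lemma}

\begin{proof}
We may assume that $I=[0,1)$ and that $f$ vanishes outside $I$. Suppose that $\#\Xi=D$. We show that $\varphi(G)\geq\delta/5$ for one of the two groups of order $D$ in Proposition~\ref{prop:HY}, which contradicts the choice of $D$.

In the trigonometric model, take $G=\Z_D$. For $\lambda\in[0,1/D]$, let $k_\xi\in\Z_D$ be the class of an integer nearest to $D\lambda\xi$. If $k_\xi=k_\eta$, then $\lambda(\xi-\eta)$ is within $1/D$ of an integer. For $\xi\neq\eta$ and a uniformly random $\lambda$, this has probability at most $4/D$. Thus, for some $\lambda$, at most $5D$ ordered pairs $(\xi,\eta)$ have $k_\xi=k_\eta$. By the Cauchy--Schwarz inequality, $k_\xi$ then takes at least $D/5$ values.

Put $F_x(j):=f(x+\lambda j)$ for $j=0,\ldots,D-1$. This vanishes unless $\abs{x}\leq1$, and
\begin{equation*}
  \Babs{\int_{-1}^1\hat F_x(k_\xi)\bar e_\xi(x)\ud x}
  =\abs{\hat f_I(\xi)}\,\Babs{\frac1D\sum_{j=0}^{D-1}e^{2\pi ij(\lambda\xi-k_\xi/D)}}\geq\frac{2\delta}{\pi}.
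\end{equation*}
Consequently
\begin{equation*}
  \frac{\delta^2}{25}\leq\frac15\cdot\frac{2\delta^2}{\pi^2}
  \leq\int\frac1D\sum_{k\in\Z_D}\abs{\hat F_x(k)}^2\ud x
  \leq\varphi(G)^2\int\Norm{F_x}{2}^2\ud x\leq\varphi(G)^2.
\end{equation*}

In the Walsh model, take $G=\Z_2^{\log_2D}$, and map its generators to independent uniform elements of the dyadic group. For the resulting homomorphism $\theta$, the characters $w_\xi\circ\theta$ and $w_\eta\circ\theta$ agree with probability $1/D$ when $\xi\neq\eta$. So, for some $\theta$, they take at least $D/2$ values. With $F_x(j):=f(x\oplus\theta(j))$, we have $\int_0^1\hat F_x(w_\xi\circ\theta)w_\xi(x)\ud x=\hat f_I(\xi)$. As before, this gives $\delta^2/2\leq\varphi(G)^2$.
\end{proof}

\begin{lemma}\label{lem:type}
If $d_1,\ldots,d_m$ are $X^*$-valued martingale differences with $\abs{d_j}\leq1$, then $\Norm{\sum_jd_j}{2}\leq3\beta m^{1-1/r}$.
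\end{lemma}

\begin{proof}
By the UMD property of $X^*$, we may insert independent random signs $\epsilon_j$ at the cost of a factor $\beta$, and then regard the $d_j$ as fixed vectors. By duality, it suffices to show that $\sum_j\abs{\E(\epsilon_jF)}\leq3m^{1-1/r}$ for every $F$ in the unit ball of $L^2(\{-1,1\}^m;X)$.

Let $G$ be a power of $\Z_2$ with $m\leq\abs{G}<2m$, and let $\chi_1,\ldots,\chi_m$ be distinct characters of $G$. Put $F_\epsilon(x):=F(\epsilon_1\chi_1(x),\ldots,\epsilon_m\chi_m(x))$. Then $\E(\epsilon_jF)=\E(\epsilon_j\hat F_\epsilon(\chi_j))$, and hence
\begin{equation*}
  \sum_j\abs{\E(\epsilon_jF)}^2\leq\abs{G}\varphi(G)^2\leq8m^{1-2/r}.
\end{equation*}
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{The tree lemma}

A \emph{top} is a pair $(I_0,\xi)$ of an admissible interval and a frequency. Its \emph{tree} at height $\delta$ is
\begin{equation*}
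  \mathbf{T}:=\{I\subseteq I_0\text{ admissible}:\size(I',\xi)\leq\delta\text{ for all dyadic }I'\text{ with }I\subseteq I'\subseteq I_0\}.
\end{equation*}
The associated maximal function, equal to zero where the maximum is empty, is
\begin{equation*}
  T_{\mathbf{T}}^*f(x):=\max_{x\in I\in\mathbf{T}}\Babs{\sum_{I\subseteq I'\subseteq I_0}T_{I'}^\xi f(x)}.
\end{equation*}
The following estimate is the only source of the factor $\kappa_q$ in our bounds.

\begin{proposition}\label{prop:tree}
For $2\leq q\leq s<\infty$, we have
\begin{equation*}
  \Norm{T_{\mathbf{T}}^*f}{s}\lesssim\frac sq\,\kappa_q\,\delta\,\abs{I_0}^{1/s}.
\end{equation*}
\end{proposition}

Let $U:=H$ in the trigonometric model, and $Ug:=\sum_{I\subseteq I_0}\xi_I\pair{g}{h_I}h_I$ in the Walsh model. In both, $U$ has norm at most $\kappa_q$ on $L^q$.

\begin{lemma}\label{lem:JN}
If $\abs{g}\leq1_{\tilde I_0}$ and $2\leq q\leq s$, then $\Norm{Ug}{s}\lesssim\frac sq\kappa_q\abs{I_0}^{1/s}$.
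\end{lemma}

\begin{proof}
Let $u:=Ug$. Let $Q:=9I_0$ in the trigonometric model and $Q:=I_0$ in the Walsh model. There is a number $B\lesssim\kappa_q$ such that
\begin{equation*}
  \ave{\abs{u-\ave{u}_J}^q}_J\leq B^q
\end{equation*}
for every $J$ obtained from $Q$ by repeated bisection. Indeed, $g1_{\tilde J}$ is handled by the $L^q$ bound, and the rest of $g$ contributes a function with oscillation $O(1)$ on $J$.

We run the John--Nirenberg argument, keeping track of $q$. The maximal $J$ with $\ave{\abs{u-\ave{u}_Q}^q}_J>(2B)^q$ have total length at most $2^{-q}\abs{Q}$. They satisfy $\abs{\ave{u}_J-\ave{u}_Q}\leq4B$, and $\abs{u-\ave{u}_Q}\leq2B$ almost everywhere outside them. By iteration,
\begin{equation*}
  \abs{\{x\in Q:\abs{u-\ave{u}_Q}>4kB\}}\leq2^{-kq}\abs{Q},\qquad k\in\N.
\end{equation*}
Together with $\abs{\ave{u}_Q}\leq\kappa_q$, this gives the required bound in $L^s(Q)$. Outside $Q$, the function $u$ vanishes in the Walsh model, and is $O(\abs{I_0}/\dist(x,I_0))$ in the trigonometric model.
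\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tree}]
We may assume that $I_0\in\mathbf{T}$, since otherwise the tree is empty. Let $g:=f\bar e_\xi$.

In the Walsh model, put $\tilde g:=\ave{g}_{I_0}1_{I_0}+\sum_{I\in\mathbf{T}}\pair{g}{h_I}h_I$. Each value of $\tilde g$ on $I_0$ is the average of $g$ on a half of some $I\in\mathbf{T}$, so $\abs{\tilde g}\leq\delta1_{I_0}$. As $T_{\mathbf{T}}^*f\leq M(U\tilde g)$, Lemma~\ref{lem:JN} gives the result.

In the trigonometric model, let $\mathbf{T}^+$ consist of the intervals of $\mathbf{T}$ and their two neighbours of equal length. The parent of a member of $\mathbf{T}^+$ shorter than $I_0$ is again in $\mathbf{T}^+$. Let $\mathscr{J}$ consist of the halves of members of $\mathbf{T}^+$ that are not themselves in $\mathbf{T}^+$. This is a finite partition of $3I_0$. By the definition of size, the integral of $g$ over any subinterval of $J\in\mathscr{J}$ has norm at most $2\delta\abs{J}$. Thus
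\begin{equation*}
  \tilde g:=\sum_{J\in\mathscr{J}}\ave{g}_J1_J
\end{equation*}
satisfies $\abs{\tilde g}\leq2\delta1_{3I_0}$. Moreover, $g-\tilde g$ has a primitive on $3I_0$ that vanishes at the endpoints of each $J\in\mathscr{J}$ and is bounded by $4\delta\abs{J}$ on $J$.

Let $x\in I\in\mathbf{T}$. The sum in the definition of $T_{\mathbf{T}}^*f(x)$ has norm $\abs{k*g(x)}$, where $k:=K_{\abs{I}/2}-K_{\abs{I_0}}$. The function $k(x-\cdot)$ vanishes outside $3I_0$, and integration by parts gives
\begin{equation*}
  \abs{k*(g-\tilde g)(x)}\lesssim\delta\sum_{J\in\mathscr{J}}\frac{\abs{J}^2}{(\abs{I}+\dist(x,J))^2}.
\end{equation*}
If $\abs{J}\geq\abs{I}$, then the ancestor of $I$ of length $\abs{J}$ lies in $\mathbf{T}$, and $J\notin\mathbf{T}^+$ forces $\dist(x,J)\geq\abs{J}$. So the right side is dominated by a multiple of $\delta\Phi(x)$, where
\begin{equation*}
  \Phi(x):=\sum_{J\in\mathscr{J}}\frac{\abs{J}^2}{(\abs{J}+\dist(x,J))^2}.
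\end{equation*}
For $v\geq0$, we have
\begin{equation*}
  \int\Phi v\lesssim\sum_{J\in\mathscr{J}}\abs{J}\inf_JMv\leq\int_{3I_0}Mv\lesssim s\abs{I_0}^{1/s}\Norm{v}{s'},
\end{equation*}
so that $\Norm{\Phi}{s}\lesssim s\abs{I_0}^{1/s}$.

Finally, $K_t$ differs from the conjugate Poisson kernel at height $t$ by at most a multiple of the Poisson kernel. Hence $\abs{K_t*\tilde g}\lesssim M(H\tilde g)+\delta$ for every $t$. Altogether,
\begin{equation*}
  T_{\mathbf{T}}^*f\lesssim M(H\tilde g)+\delta1_{I_0}+\delta\Phi,
\end{equation*}
and we conclude by Lemma~\ref{lem:JN} and $\kappa_q\gtrsim q$.
\end{proof}

\section{The dimension lemma}

A \emph{tile} is a pair $P=(I_P,\xi_P)$ of a dyadic interval, admissible or not, and a frequency. It is \emph{$\delta$-heavy} if $\abs{\hat f_{I_P}(\xi_P)}\geq\delta$.

We list every finite collection of tiles by decreasing length of $I_P$, breaking ties arbitrarily, and subcollections inherit the order. The \emph{predecessors} of $P$ are the earlier tiles $P'$ with $I_{P'}\supseteq I_P$. A \emph{signed sum} of some frequencies is a combination of them with coefficients in $\{-1,0,1\}$. A collection is \emph{$Q$-dissociated} if each $\xi_P$ is at distance greater than $Q/\abs{I_P}$ from every signed sum of the frequencies of the predecessors of $P$.

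\begin{proposition}\label{prop:dimension}
There is an absolute constant $C_1\geq1$ with the following property. Let $\abs{f}\leq1$, $0<\delta\leq1$ and $Q\geq C_1/\delta$. Let $\mathbf{P}$ be a finite $Q$-dissociated collection of $\delta$-heavy tiles, whose intervals lie in a dyadic interval $I_0$. Then $\nu:=\sum_{P\in\mathbf{P}}1_{I_P}$ satisfies
\begin{equation*}
  \int_{I_0}\nu^2\lesssim m^2\abs{I_0},\qquad m:=\lceil(48\beta/\delta)^r\rceil.
\end{equation*}
\end{proposition}

\begin{proof}
It suffices to prove that
\begin{equation}\label{eq:half}
  \abs{\{\nu\geq m\}}\leq\tfrac12\abs{I_0}.
\end{equation}
Indeed, $\{\nu\geq km\}$ is the disjoint union of the intervals $I_P$ of the tiles with exactly $km-1$ predecessors. The tiles that have such a $P$ as a predecessor form a $Q$-dissociated collection inside $I_P$. So \eqref{eq:half} iterates to $\abs{\{\nu\geq km\}}\leq2^{-k}\abs{I_0}$.

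Let $x$ be uniformly distributed in $I_0$. Let $P_1,P_2,\ldots,P_{\nu(x)}$ be the tiles whose intervals contain $x$, in order, and give $P_j$ a dummy value for $j>\nu(x)$. If $P$ has exactly $j-1$ predecessors, then $\{P_j=P\}=I_P$, and on this set $P_1,\ldots,P_{j-1}$ are those predecessors. Choose unit vectors $x_P^*\in X^*$ with $\pair{\hat f_{I_P}(\xi_P)}{x_P^*}\geq\delta$. Put $x_j^*:=x_{P_j}^*$ for $j\leq\nu$, and $x_j^*:=0$ otherwise.

We enlarge the probability space by variables $z_1,\ldots,z_m$ on the unit circle, which are independent given $x$. For $j\leq\nu(x)$, the density of $z_j$ with respect to normalized arc length is $1+\operatorname{Re}(z\,e_{\xi_{P_j}}(x))$, so that its conditional mean is $\frac12\bar e_{\xi_{P_j}}(x)$. The other $z_j$ are uniform. With $n:=\E\min\{\nu,m\}$, we obtain
\begin{equation}\label{eq:pairing}
  \frac{\delta}{2}\,n\leq\E\Big\langle f(x),\sum_{j=1}^mz_jx_j^*\Big\rangle\leq\E\Babs{\sum_{j=1}^mz_jx_j^*}.
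\end{equation}

The last sum is nearly a martingale. To see this, let
\begin{equation*}
  \mathscr{G}_j:=\sigma(P_1,\ldots,P_{j+1},z_1,\ldots,z_j),\qquad c_j:=\E(z_j\mid\mathscr{G}_{j-1}).
\end{equation*}
Consider a tile $P$ with $j-1$ predecessors, whose frequencies are $\xi_1,\ldots,\xi_{j-1}$. On $I_P$, the conditional density of $z=(z_1,\ldots,z_{j-1})$ given $x$ is the Riesz product
\begin{equation*}
  \Pi_z(x):=\prod_{l<j}\big(1+\operatorname{Re}(z_le_{\xi_l}(x))\big),
\end{equation*}
and therefore
\begin{equation*}
  \E\big(\abs{c_j}1_{I_P}\big)=\frac{1}{2\abs{I_0}}\int\Babs{\int_{I_P}\Pi_z(x)\bar e_{\xi_P}(x)\ud x}\ud z.
\end{equation*}
All frequencies of $\Pi_z\bar e_{\xi_P}$ exceed $Q/\abs{I_P}$ in absolute value. In the Walsh model, the inner integral is thus zero.

In the trigonometric model, fix a Schwartz function of integral one with spectrum in $[-1,1]$. Let $\phi$ be the convolution of $1_{I_P}$ with its $L^1$-normalized dilate to the scale $\abs{I_P}/Q$. Then $\int_\R\phi\,\Pi_z\bar e_{\xi_P}=0$, so $1_{I_P}$ may be replaced by $1_{I_P}-\phi$ in the inner integral. Since $\Pi_z(x)\geq0$ and $\int\Pi_z(x)\ud z=1$ for all real $x$, the double integral is at most $\Norm{1_{I_P}-\phi}{1}\lesssim\abs{I_P}/Q$.

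Summing over $P$ and taking $C_1$ large, we find in both models that
\begin{equation*}
  \E\sum_{j=1}^m\abs{c_jx_j^*}\leq\frac{\delta}{4}\,n.
\end{equation*}
The functions $(z_j-c_j)x_j^*$ are martingale differences for $(\mathscr{G}_j)$, bounded by $2$. By \eqref{eq:pairing} and Lemma~\ref{lem:type}, we get $\frac{\delta}{4}n\leq6\beta m^{1-1/r}$. This gives $n\leq m/2$, which implies \eqref{eq:half}.
\end{proof}

\section{The size lemma}

A collection of tiles is \emph{$R$-separated} if
\begin{equation*}
  P\neq P',\quad I_P\subseteq I_{P'}\qquad\Longrightarrow\qquad\abs{\xi_P-\xi_{P'}}>R/\abs{I_P}.
\end{equation*}

\begin{proposition}\label{prop:size}
There is an absolute constant $C_0\geq1$ with the following property. Let $f$ be integrable with $\abs{f}\leq1$, let $0<\delta\leq\frac12$, and put $R:=\delta^{-C_0\rho}$. Then every $R$-separated collection $\mathbf{P}$ of $\delta$-heavy tiles satisfies
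\begin{equation*}
  \sum_{P\in\mathbf{P}}\abs{I_P}\leq\delta^{-C_0\rho}\Norm{f}{1}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $D$ be the least power of two greater than $(20/\delta)^r$, and let $m$ be as in Proposition~\ref{prop:dimension}. Since $\delta\leq\frac12$ and $r\log(e\beta)\lesssim\rho$, we can choose $C_0$ so that $R$ exceeds any given absolute multiple of $\delta^{-2}Dm^2$.

We may assume that $\mathbf{P}$ is finite. The maximal intervals $I_0$ among the $I_P$ are disjoint, and satisfy $\delta\abs{I_0}\leq\int_{I_0}\abs{f}$. So we may also assume that all $I_P$ lie in one $I_0$, and prove that
\begin{equation}\label{eq:localCount}
  \sum_{P\in\mathbf{P}}\abs{I_P}\lesssim\delta^{-1}Dm^2\abs{I_0}.
\end{equation}

Going through $\mathbf{P}$ in order, call $P$ a \emph{generator} if $\xi_P$ is at distance greater than $R/(4\abs{I_P})$ from all signed sums of the frequencies of the generators among its predecessors. The generators are $(R/4)$-dissociated, so Proposition~\ref{prop:dimension} applies to their counting function $\nu$. For $x\in I_0$, let
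\begin{equation*}
  \Lambda(x):=\big\{\lfloor\log_2\abs{\xi_P-\xi_{P'}}\rfloor:P\neq P'\text{ in }\mathbf{P},\ x\in I_P\cap I_{P'}\big\}.
\end{equation*}
We claim that
\begin{equation}\label{eq:fewScales}
  \#\Lambda(x)\lesssim\nu(x)^2.
\end{equation}

If $x\in I_P$, then $\xi_P$ is within $R/(4\abs{I_P})$ of a signed sum $\sigma_P$ of the frequencies of the $\nu(x)$ generators above $x$. By separation, two such tiles satisfy
\begin{equation*}
  \tfrac12\abs{\xi_P-\xi_{P'}}\leq\abs{\sigma_P-\sigma_{P'}}\leq\tfrac32\abs{\xi_P-\xi_{P'}}.
\end{equation*}
Choose $n\geq\frac14\#\Lambda(x)$ elements of $\Lambda(x)$ in one residue class modulo $4$. They yield differences $\tau_1,\ldots,\tau_n$ of the form $\sigma_P-\sigma_{P'}$, which are nonzero and satisfy $\abs{\tau_{l+1}}>2\abs{\tau_l}$. The $2^n$ subset sums of the $\tau_l$ are therefore distinct. Each is an integer combination of $\nu(x)$ frequencies with coefficients in $[-2n,2n]$. Hence $2^n\leq(4n+1)^{\nu(x)}$, and \eqref{eq:fewScales} follows.

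Let $\ell$ be the least of the lengths $\abs{I_P}$. Let $\mathscr{J}$ consist of the dyadic subintervals of $I_0$ of length $\ell$, together with the longer dyadic intervals $J$ such that
\begin{equation*}
  J\subseteq I_P\cap I_{P'}\quad\text{and}\quad D\leq\abs{J}\abs{\xi_P-\xi_{P'}}<2D\qquad\text{for some }P,P'\in\mathbf{P}.
\end{equation*}
If $J$ is of the second kind and $x\in J$, then $\log_2(D/\abs{J})\in\Lambda(x)$. By \eqref{eq:fewScales} and Proposition~\ref{prop:dimension},
\begin{equation}\label{eq:checkpoints}
  \sum_{J\in\mathscr{J}}\abs{J}\leq\int_{I_0}(1+\#\Lambda)\lesssim m^2\abs{I_0}.
\end{equation}

Let $\mathscr{J}(P)$ be the maximal members of $\mathscr{J}$ among those contained in $I_P$. They partition $I_P$. We observe that
\begin{equation}\label{eq:stillApart}
  P\neq P',\quad J\in\mathscr{J}(P)\cap\mathscr{J}(P')\qquad\Longrightarrow\qquad\abs{\xi_P-\xi_{P'}}\geq D/\abs{J}.
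\end{equation}
To check this, let $I_P\subseteq I_{P'}$, so that $\abs{I_P}\abs{\xi_P-\xi_{P'}}>R\geq D$. If $\abs{J}\abs{\xi_P-\xi_{P'}}<D$, then some dyadic $J'$ with $J\subsetneq J'\subseteq I_P$ has $\abs{J'}\abs{\xi_P-\xi_{P'}}\in[D,2D)$. But then $J'\in\mathscr{J}$, against the maximality of $J$.

The coefficient $\hat f_{I_P}(\xi_P)$ is the weighted average of the $\hat f_J(\xi_P)$, $J\in\mathscr{J}(P)$, each of which has norm at most $1$. So the $J\in\mathscr{J}(P)$ with $\abs{\hat f_J(\xi_P)}\geq\delta/2$ have total length at least $\delta\abs{I_P}/2$. By \eqref{eq:stillApart} and Lemma~\ref{lem:oneScale}, a given $J$ arises in this way from fewer than $D$ tiles. Thus
\begin{equation*}
  \frac{\delta}{2}\sum_{P\in\mathbf{P}}\abs{I_P}\leq D\sum_{J\in\mathscr{J}}\abs{J},
\end{equation*}
and \eqref{eq:localCount} follows from \eqref{eq:checkpoints}.
\end{proof}

\begin{remark}
The exponent in Proposition~\ref{prop:size} has to grow at least linearly with $\beta$. Let $X=\ell^s$ with an integer $s\geq2$, so that $\beta\lesssim s$. For widely spaced integers $\xi_k$, the function $f=\frac12\,1_{[0,1)}(e_{\xi_k})_{k=1}^{2^s}$ has $2^s$ separated $\frac12$-heavy tiles over $[0,1)$.
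\end{remark}

The tree and size lemmas combine to an estimate for bounded functions.

\begin{lemma}\label{lem:restricted}
Let $f$ be integrable with $\abs{f}\leq1$. If $1<p<\infty$, $q\geq2$ and $s\geq\max\{p,q,2C_0\rho p'\}$, then
\begin{equation*}
  \Norm{\mathscr{M}f}{p}\lesssim p'\,\frac sq\,\kappa_q\Norm{f}{1}^{1/p}.
\end{equation*}
\end{lemma}

\begin{proof}
For admissible $I$, define
\begin{equation*}
  \size^*(I,N):=\sup\big\{\size(I',\eta):I'\supseteq I\text{ admissible},\ \abs{\eta-N}\leq1/\abs{I}\big\}.
\end{equation*}
This is at most $3$, and it can only increase when $I$ shrinks. For each power of two $\delta\leq2$, the admissible intervals in
\begin{equation*}
  \mathscr{I}_\delta(x,N):=\{I\ni x:\delta<\size^*(I,N)\leq2\delta\}
\end{equation*}
therefore have consecutive lengths. By Lemma~\ref{lem:basic}(a), intervals with $\size^*(I,N)=0$ contribute nothing to $\mathscr{M}f$, and $\mathscr{I}_\delta(x,N)$ is empty unless $x$ lies in
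\begin{equation*}
  \Omega_\delta:=\{Mf>\delta/3\},\qquad\abs{\Omega_\delta}\lesssim\Norm{f}{1}/\delta.
\end{equation*}

Fix $\delta$, and let $R:=(8/\delta)^{C_0\rho}$. Consider the $(\delta/8)$-heavy tiles $(J,\eta)$ for which $4\abs{J}/\delta$ is an admissible length. Treating the lengths in decreasing order, we select such tiles for as long as the selection remains $R$-separated. By Proposition~\ref{prop:size}, this ends with a finite collection. For each tile $(J,\eta)$ under consideration, there is then a selected $(J',\xi)$ with
\begin{equation}\label{eq:cover}
  J'\supseteq J,\qquad\abs{\eta-\xi}\leq R/\abs{J}.
\end{equation}
To a selected $(J',\xi)$ we attach the tops $(I_0,\xi)$ with $\abs{I_0}=4\abs{J'}/\delta$ and $J'\subseteq\tilde I_0$; there are at most three. Let $\mathscr{T}_\delta$ be the family of trees at height $2\delta$ with these tops. By Proposition~\ref{prop:size}, their top intervals have total length at most $12R\Norm{f}{1}/\delta$.

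We claim that, for all $x$ and $N$,
\begin{equation}\label{eq:level}
  \Babs{\sum_{I\in\mathscr{I}_\delta(x,N)}T_I^Nf(x)}\lesssim G_\delta(x):=1_{\Omega_\delta}(x)\Big(\rho\,\delta\log\frac{8}{\delta}+\max_{\mathbf{T}\in\mathscr{T}_\delta}T_{\mathbf{T}}^*f(x)\Big).
\end{equation}
Let $I_1$ be the largest interval of $\mathscr{I}_\delta(x,N)$. There are an admissible $I'\supseteq I_1$ and an $\eta$ with $\abs{\eta-N}\leq1/\abs{I_1}$ and $\size(I',\eta)>\delta$. Lemma~\ref{lem:basic}(c) provides a $(\delta/8)$-heavy tile $(J,\eta)$, and \eqref{eq:cover} a selected tile $(J',\xi)$. Let $I_0$ be the ancestor of $I'$ of length $4\abs{J'}/\delta$. The set $\tilde I_0$ contains $J$, and is a union of dyadic intervals longer than $J'$, so it contains $J'$. Thus $(I_0,\xi)$ is the top of some $\mathbf{T}\in\mathscr{T}_\delta$, and
\begin{equation*}
  I_1\subseteq I_0,\qquad\abs{I_1}\abs{N-\xi}\leq1+4R/\delta.
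\end{equation*}

It follows that only $O(\rho\log(8/\delta))$ intervals $I\in\mathscr{I}_\delta(x,N)$ have $\abs{I}\abs{N-\xi}>\delta/4$. Each of them contributes $O(\delta)$, by Lemma~\ref{lem:basic}(a). In the remaining terms we replace $N$ by $\xi$. By Lemma~\ref{lem:basic}(b), the errors are dominated by a geometric series with sum $O(\delta)$. For each remaining $I$ we have $\abs{N-\xi}\leq1/\abs{I}$, so that
\begin{equation*}
  \size(I'',\xi)\leq\size^*(I,N)\leq2\delta\qquad\text{for all admissible }I''\supseteq I,
\end{equation*}
and hence $I\in\mathbf{T}$. These intervals have consecutive lengths, so their terms add up to at most $2T_{\mathbf{T}}^*f(x)$ in norm. This proves \eqref{eq:level}.

We dominate the maximum in \eqref{eq:level} by the $\ell^s$ sum, and apply Proposition~\ref{prop:tree} and H\"older's inequality on $\Omega_\delta$. This gives
\begin{equation*}
  \Norm{G_\delta}{p}\lesssim\Big(\rho\log\frac{8}{\delta}+\frac sq\,\kappa_qR^{1/s}\Big)\,\delta\,\Big(\frac{\Norm{f}{1}}{\delta}\Big)^{1/p}.
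\end{equation*}
By the choice of $s$, we have $R^{1/s}\leq(8/\delta)^{1/(2p')}$ and $\rho\log(8/\delta)\leq s(8/\delta)^{1/(2p')}$. Using $\kappa_q\gtrsim q$ again, we get
\begin{equation*}
  \Norm{G_\delta}{p}\lesssim\frac sq\,\kappa_q\,\delta^{1/(2p')}\Norm{f}{1}^{1/p}.
\end{equation*}
The lemma follows by summing over $\delta=2,1,\frac12,\ldots$.
\end{proof}

\section{General $f\in L^p$}

It remains to remove the assumption that $f$ is bounded. This is an interpolation, which we write out because its constant must stay bounded as $p\to\infty$.

\begin{lemma}\label{lem:interpolation}
Let $1<p<\infty$ and $p_0:=(p+1)/2$. Suppose that $\Norm{\mathscr{M}f}{t}\leq B\Norm{f}{1}^{1/t}$ for $t\in\{p_0,2p\}$ and all integrable $f$ with $\abs{f}\leq1$. Then $\Norm{\mathscr{M}f}{p}\lesssim p'B\Norm{f}{p}$ for all $f\in L^p$.
\end{lemma}

\begin{proof}
For $k\in\Z$, let $F_k:=\{2^{k-1}<\abs{f}\leq2^k\}$ and $u_k:=B^{-1}\mathscr{M}(2^{-k}f1_{F_k})$, so that $\mathscr{M}f\leq B\sum_k2^ku_k$. The function
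\begin{equation*}
  V:=\sup_k2^k\max\{u_k^{p_0/p},u_k^2\}
\end{equation*}
satisfies
\begin{equation*}
  \int V^p\leq\sum_k2^{kp}\int(u_k^{p_0}+u_k^{2p})\leq2\sum_k2^{kp}\abs{F_k}\leq2^{p+1}\Norm{f}{p}^p.
\end{equation*}
Where $0<V<\infty$, its definition gives
\begin{equation*}
  2^ku_k\leq V\min\big\{(2^k/V)^{1/2},(V/2^k)^{p/p_0-1}\big\}.
\end{equation*}
Since $p/p_0-1\geq1/(2p')$, summation in $k$ yields $\sum_k2^ku_k\lesssim p'V$.
\end{proof}

Let $q:=\max\{p,2\}$ and $s:=2p+4C_0\rho p'$. The dual exponents of $p_0$ and $2p$ are at most $2p'$, so Lemma~\ref{lem:restricted} applies at both exponents. It verifies the hypothesis of Lemma~\ref{lem:interpolation} with $B\lesssim p'(s/q)\kappa_q$. Therefore
\begin{equation*}
  \Norm{\mathscr{M}f}{p}\lesssim(p')^2\,\frac{p+\rho p'}{q}\,\kappa_q\Norm{f}{p}.
\end{equation*}
The constant is $O((1+\rho/p)\kappa_p)$ for $p\geq2$, and $O((p')^3\rho\,\kappa_2)$ for $p\leq2$. Together with the reductions of Section~2, this proves Theorem~\ref{thm:main}.

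\end{document}
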